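\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}^1}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{spt}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\rest}{\lfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Principal values and rectifiability]{The kernels whose principal values detect rectifiability in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a non-zero real analytic kernel in the plane, scalar or vector valued, which is odd and homogeneous of degree $-1$. We prove that if $K$ has no axis of symmetry, then a set of finite length is rectifiable if and only if the principal values associated with $K$ exist almost everywhere on it. Thus a generic kernel characterizes rectifiability. For sets of positive lower density we determine all the kernels with this property: it fails exactly when $K$ vanishes on one of its axes of symmetry. In other words, the counterexamples found by Huovinen are the only ones.
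\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega:\C\setminus\{0\}\to\R^N$ be odd, homogeneous of degree zero, real analytic and not identically zero, and put $K(z)=\Omega(z)/|z|$. For a finite Borel measure $\mu$, consider the truncated singular integrals and their principal value,
$$T_\ve\mu(x)=\int_{|y-x|>\ve}K(y-x)\,d\mu(y),\qquad T\mu(x)=\lim_{\ve\to0}T_\ve\mu(x).$$
We say that $T\mu(x)$ exists if the limit exists and is finite.

A set $E$ with $\HH(E)<\infty$ is rectifiable if countably many Lipschitz graphs cover $\HH$-almost all of it. It is purely unrectifiable if it meets every Lipschitz graph in a set of zero length. If $E$ is rectifiable, then $T(\HH\rest E)$ exists almost everywhere on $E$ for every kernel $K$, see \cite[Chapter 20]{M2}. Whether good behaviour of $T$ forces rectifiability depends on the kernel, and the question has been studied in two forms.

In the first form one assumes that $T$ is bounded in $L^2(\HH\rest E)$. For the Cauchy kernel, $E$ is then rectifiable by the theorem of David and L\'eger \cite{Le}. Chousionis, Mateu, Prat and Tolsa \cite{CMPT} proved the same for $(\re z)^{2n-1}/|z|^{2n}$. They asked for a description of all the homogeneous kernels that force rectifiability, and pointed out that not even a candidate class was known. Further positive results for the family
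\begin{equation}\label{kt}
k_t(z)=\frac{(\re z)^3}{|z|^4}+t\,\frac{\re z}{|z|^2}
\end{equation}
are due to Chunaev, Mateu and Tolsa \cite{Ch,CMT1,CMT2}. There are counterexamples by Huovinen \cite{H2} for $t=-1$, and by Jaye and Nazarov \cite{JN} for $\bar z/z^2$, hence for $t=-3/4$.

In the second form one assumes that the principal values exist almost everywhere. For sets of positive lower density, that is, such that
$$\liminf_{r\to0}\frac{\HH(E\cap B(x,r))}{r}>0\quad\text{for $\HH$-a.e.\ }x\in E,$$
Mattila \cite{M1} deduced rectifiability in the case of the Cauchy kernel. Mattila and Preiss \cite{MP} treated the Riesz kernels and raised the question for other kernels. Huovinen \cite{H1} answered it for $z^k/|z|^{k+1}$ with $k$ odd, and Villa \cite{V} for $\Omega$ close to an isometry of the circle. The density assumption was removed by Tolsa \cite{T1,T2} for the Cauchy and Riesz kernels, and by Jaye and Merch\'an \cite{JM} for $z^k/|z|^{k+1}$. See \cite{M3} for a survey. Each of these results uses the particular form of its kernel.

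To state the known obstruction, write $\omega(\theta)=\Omega(e^{i\theta})$. We call a direction $\theta$ (modulo $\pi$) \emph{null} if $\omega(\theta)=0$. We call it an \emph{axis} of $K$ if
$$\omega(\theta+t)=\omega(\theta-t)\quad\text{for all }t,$$
that is, if $K$ is invariant under reflection in the line $e^{i\theta}\R$. A measure $\nu$ is AD-regular if $\nu(B(x,r))\approx r$ for $x\in\supp\nu$ and $0<r<\operatorname{diam}\supp\nu$, and a closed set $E$ is AD-regular if it is the support of $\HH\rest E$ and this measure is AD-regular.

\begin{theorem}[\cite{H2}]\label{huo}
If $K$ has a null axis, there is a compact, AD-regular, purely unrectifiable set $E$ such that $T(\HH\rest E)$ exists $\HH$-a.e.\ on $E$.
\end{theorem}

We show that, apart from reflection symmetry, nothing about the kernel matters. Our first result needs no density assumption.

\begin{theorem}\label{thmA}
Suppose that $K$ has no axis. Then a Borel set $E$ with $\HH(E)<\infty$ is rectifiable if and only if $T(\HH\rest E)$ exists $\HH$-a.e.\ on $E$.
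\end{theorem}

A direction is an axis only if it is an axis of every Fourier component of $\omega$. So Theorem \ref{thmA} applies to an open and dense class of kernels. This class contains the Cauchy kernel and the kernels of \cite{JM}. It also contains real kernels, for example $\omega=\cos\theta+\sin3\theta$, and these may have any number of zeros, of any order.

For sets of positive lower density we obtain the complete answer.

\begin{theorem}\label{thmB}
The following are equivalent.
\begin{enumerate}
\item $K$ has no null axis.
\item Every Borel set $E$ of finite length and positive lower density on which $T(\HH\rest E)$ exists $\HH$-a.e.\ is rectifiable.
\item The same holds for every compact AD-regular set $E$.
\end{enumerate}
\end{theorem}

For instance, the only exception in the family \eqref{kt} is $t=-1$.

Two things are not done here. We do not characterize the kernels in the $L^2$ form of the problem. The answer there is different, because $\bar z/z^2$ has no axis; Theorem \ref{thmA} does show that principal values must fail to exist in every $L^2$ counterexample for a kernel without an axis. Also, we do not know whether the density assumption in Theorem \ref{thmB} can be dropped when $K$ has an axis.

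We follow \cite{P,M1,MP} in passing to tangent measures, and these turn out to be symmetric with respect to $\Omega$. For general $\Omega$ we do not classify symmetric measures. Instead we prove in Section 2 that they are rectifiable, by separating the Fourier components of $\omega$. In Section 3 we prove that those which are nearly flat at all large scales lie on a line. Section 4 reduces both theorems to the study of one extremal flat tangent measure. The extremality supplies the information that a single real singular integral does not. Section 5 contains a stopping time construction modelled on \cite{DS,Le}. In Section 6 we linearize $T$ on the resulting Lipschitz graph, an idea used for particular kernels in \cite{T2,JM}. Section 7 completes the proofs.

Constants denoted by $c$ or $C$ are positive and may vary from line to line. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. We rotate the plane, and the kernel with it, whenever this is convenient.

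\section{Symmetric measures: rectifiability}

There are finitely many null directions. If $\theta,\theta'$ are axes, then $2(\theta-\theta')$ is a period of $\omega$. Since $\omega(\theta+\pi)=-\omega(\theta)$, there are finitely many axes, and no two are perpendicular. A line is \emph{axial} if its direction is an axis. A \emph{flat} measure is a positive multiple of length on a line.

For a Radon measure $\nu$ and $\vp\in C_c^\infty(0,\infty)$, consider the smooth function
$$\Phi^\nu_\vp(x)=\int\Omega(y-x)\,\vp(|y-x|)\,d\nu(y).$$
Let $Z(\nu)$ be the set where all these functions vanish, and $Z_\infty(\nu)$ the set where they all vanish to infinite order. The condition $x\in Z(\nu)$ passes to limits in $x$ and weak limits in $\nu$. Fix $C_0>0$. We call $\nu$ \emph{symmetric} if
$$\supp\nu\subset Z(\nu)\quad\text{and}\quad \nu(B(x,r))\le C_0r\ \text{ for all }x\in\C,\ r>0.$$

Suppose that a circle centred at $x\in Z(\nu)$ meets $\supp\nu$ in finitely many points $u$. Suppose also that near each of them $\nu$ has a continuous density $g$ on a smooth arc transversal to the circle. Letting $\vp$ concentrate at the radius of the circle gives
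\begin{equation}\label{circle}
\sum_u\frac{\Omega(u-x)\,g(u)}{|\cos\phi_u|}=0,
\end{equation}
where $\phi_u$ is the angle between $u-x$ and the arc at $u$.

\begin{lemma}\label{lines}
Let $L$ be a line.
\begin{enumerate}
\item If the direction of $L$ is not null, every non-zero symmetric measure on $L$ is flat.
\item If $L$ is not axial, $x\notin L$, and $J\subset(\dist(x,L),\infty)$ is an open interval, then $\Phi_\vp^{\HH\rest L}(x)\ne0$ for some $\vp\in C_c^\infty(J)$. In particular $Z(\HH\rest L)=L$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the measure is invariant under reflection in each point of its support. It has no atoms, so it is invariant under arbitrarily small translations along $L$.

For (2) take $L=\R$ and $x=-ih$. With $\theta=\arctan(h/s)$,
\begin{equation}\label{offline}
\Phi_\vp^{\HH\rest\R}(-ih)=\int_0^\infty\bigl(\omega(\theta)-\omega(-\theta)\bigr)\,\vp\bigl(\sqrt{s^2+h^2}\bigr)\,ds .
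\end{equation}
The analytic function $\omega(\theta)-\omega(-\theta)$ vanishes on no interval.
\end{proof}

\begin{lemma}\label{arc}
Let $\nu$ be symmetric, and let $\Gamma$ be a smooth open arc disjoint from the closure of $\supp\nu\setminus\Gamma$. Let $\theta(u)$ be its tangent angle, and suppose that some coordinate $\omega_1$ of $\omega$ satisfies $\omega_1(\theta(u))\neq0$ on $\Gamma$. Then $\nu\rest\Gamma=g\,\HH\rest\Gamma$, where $g(u)^2\,\omega_1(\theta(u))$ is constant.
\end{lemma}

\begin{proof}
Parametrize $\Gamma$ by arc length, and assume that it meets $\supp\nu$. The growth condition gives a bounded density $g$. For $u$ near $x$, let $\iota_x(u)$ be the point on the other side of $x$ at the same Euclidean distance from $x$, and let $\theta(x,u)$ be the angle of the chord, with $\theta(x,x)=\theta(x)$. Both are smooth in $(x,u)$. For $x\in\supp\nu$ and a.e.\ $u$ near $x$, symmetry says that
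\begin{equation}\label{invol}
\omega_1(\theta(x,u))\,g(u)=\omega_1(\theta(x,\iota_xu))\,g(\iota_xu)\,|\iota_x'(u)|.
\end{equation}
An endpoint of a gap of $\supp\nu$ in $\Gamma$ would therefore be an atom. Hence $\Gamma\subset\supp\nu$.

Average \eqref{invol}, solved for $g(u)$, against a bump function in $x$, and use $\iota_xu$ as the variable of integration. This shows that $g$ is smooth. We have $\iota_x(x+t)=x-t+O(t^3)$ and $\theta(x,x+t)=\theta(x)+\theta'(x)t/2+O(t^2)$. So the first order terms of \eqref{invol} give $2g'\,\omega_1(\theta)+g\,(\omega_1(\theta))'=0$.
\end{proof}

Expand a coordinate of $\omega$ as $\sum_{k\text{ odd}}(a_k\cos k\theta+b_k\sin k\theta)$. We call the harmonic polynomials $r^k(a_k\cos k\theta+b_k\sin k\theta)$, for all $k$ and all coordinates, the \emph{components} of $\Omega$.

\begin{lemma}\label{infinite}
Let $\nu$ be symmetric. If $Z_\infty(\nu)$ is not contained in a line, then $P(\partial)\nu=0$ for every component $P$ of $\Omega$.
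\end{lemma}

\begin{proof}
We may take $\Omega$ scalar. Suppose first that $0\in Z_\infty(\nu)$. Let $\mathcal U$ be the space of distributions on $\C\setminus\{0\}$ that annihilate $\omega(\theta)\vp(r)$ for all $\vp\in C_c^\infty(0,\infty)$. It is invariant under $r\partial_r$ and under multiplication by $r^2$, and it contains all derivatives of $\nu$. Fix $u=\partial^\alpha\nu$. Since
$$r^{2q}\Delta^q=\prod_{j=0}^{q-1}\bigl((r\partial_r-2j)^2+\partial_\theta^2\bigr),$$
induction on $q$ gives $\partial_\theta^{2q}u\in\mathcal U$ for every $q\ge0$.

Thus all even derivatives of the real analytic function $t\mapsto\langle u,\omega(\theta+t)\vp(r)\rangle$ vanish at $0$, and this function is odd. Integrating it against $\cos kt$ over a period, we find
$$\langle\partial^\alpha\nu,\,P\,\vp(|\cdot|)\rangle=0\quad\text{for all }\vp\in C_c^\infty(0,\infty),$$
where $P$ is the component of degree $k$.

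By approximation this holds for $\vp=r^{2n}e^{-tr^2}$ when $2n>|\alpha|$ and $t>0$. So $\langle\partial^\alpha\nu,Pe^{-t|y|^2}\rangle$ is a polynomial in $t$. By the growth condition its modulus is at most $Ct^{(|\alpha|-k-1)/2}$ for all $t>0$. It is therefore a constant multiple of this power of $t$.

Put $W=P(\partial)\nu$. As $P$ is harmonic, $P(\partial)e^{-t|y|^2}=(-2t)^kPe^{-t|y|^2}$. Hence
$$\langle W,h(\sqrt t\,\cdot)\rangle=t^{(k-1)/2}\langle W,h\rangle$$
for every derivative $h$ of $e^{-|y|^2}$. These functions span a dense subspace of the Schwartz class, so $W$ is homogeneous of degree $-k-1$.

We have shown that $(y-x)\cdot\nabla W=-(k+1)W$ for every $x\in Z_\infty(\nu)$. Three non-collinear points $x$ give $\nabla W=0$, and then $W=0$.
\end{proof}

A non-zero component $P$ is a product of $k$ pairwise independent real linear forms. So $P(\partial)\nu=0$ implies
\begin{equation}\label{diff}
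\prod_{j=1}^k(I-\tau_{t_je_j})\,\nu=0\quad\text{for all }t_1,\dots,t_k\in\R,
\end{equation}
where $\tau_v$ is translation by $v$ and the unit vectors $e_j$ are pairwise non-parallel.

\begin{propo}\label{rect}
Let $\nu$ be symmetric. If $K$ has no axis, or if $\nu$ is AD-regular, then $\nu=g\,\HH\rest S$, where $S$ is a countable union of Lipschitz graphs.
\end{propo}

\begin{proof}
By the growth condition it is enough to show that such a set $S$ carries $\nu$. Fix a countable dense family of functions $\vp$. Each point of $Z(\nu)\setminus Z_\infty(\nu)$ lies in a set $\{G=0,\ \nabla G\ne0\}$, where $G$ is a coordinate of a derivative of one of the corresponding $\Phi^\nu_\vp$. So $Z(\nu)\setminus Z_\infty(\nu)$ is covered by countably many $C^\infty$ curves, and we are done if $Z_\infty(\nu)$ lies in a line.

Otherwise Lemma \ref{infinite} applies. If all components of $\Omega$ vanish at $e^{i\theta}$, then $\theta+\pi/2$ is an axis, because their degrees are odd. So if there is no axis, $\widehat\nu$ is supported at the origin. Then $\nu$ is a polynomial, and it is zero by the growth condition.

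If $\nu$ is AD-regular, its support has $\sigma$-finite length. Let $A$ be a purely unrectifiable Borel subset of it. By \eqref{diff}, $\nu$ is at most the sum of its translates by the vectors $\sum_{j\in J}t_je_j$, where $J\subset\{1,\dots,k\}$ has odd cardinality. Average over $(t_j)\in[0,1]^k$. The terms with $\#J\geq3$ become absolutely continuous with respect to area, so they vanish on $A$. The terms with $\#J=1$ vanish on $A$ because $A$ meets every line in zero length. Thus $\nu(A)=0$.
\end{proof}

\section{Symmetric measures: flatness at infinity}

Write $\nu_{x,r}(B)=r^{-1}\nu(x+rB)$. Let $\MM$ be the set of Radon measures with $\nu(B(0,r))\le C_0r$ for all $r>0$. It is compact for weak convergence, which is metrized on it by
$$\delta(\nu,\nu')=\sup\Bigl\{\Bigl|\int f\,d\nu-\int f\,d\nu'\Bigr|:\ |f(z)|+|\nabla f(z)|\le(1+|z|)^{-3}\Bigr\}.$$
Fix $\nu_0=c_0\HH\rest\R\in\MM$ with $c_0>0$. In this section we study symmetric measures such that
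\begin{equation}\label{near}
\delta(\nu_{0,r},\nu_0)\le\eta\quad\text{for all }r\ge1.
\end{equation}

\begin{propo}\label{liou}
Suppose that $\R$ is not axial. If $\eta$ is small enough, depending on $K$, $C_0$ and $c_0$, then every symmetric measure satisfying \eqref{near} is carried by a line.
\end{propo}

\begin{proof}
Since $Z(\nu_0)=\R$, compactness gives $\ve=\ve(\eta)>0$, tending to $0$ with $\eta$, such that
$$Z(\nu)\setminus B(0,1)\subset\{|\im z|\le\ve|\re z|\}.$$
We take $\eta$ so small that no direction of slope at most $2\ve$ in modulus is an axis, and none is null except perhaps $0$. We may also assume that each of the strips $\{R<\pm\re z<2R\}$, $R\ge1$, has mass at least $c_0R/2$.

\smallskip
\emph{Step 1: the support is algebraic.} (For unweighted circular means of compactly supported functions, a fact of this kind is used in \cite{AQ}.) Let $m$ be the least odd integer with $\omega^{(m)}(0)\ne0$, and fix a non-zero $\vp\ge0$. By \eqref{offline}, some coordinate of $\Phi^{\nu_0}_\vp$ has a non-zero derivative of order $m$ at the origin. Let $G_R(x)$ be the same coordinate of $R^m\Phi_\vp^{\nu_{0,R}}(x/R)$, and let $P_R$ be its Taylor polynomial of degree $m$.

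For small $\eta$ we have $\|P_R\|\ge c$ for all $R\geq1$. Also $G_R=0$ on $\supp\nu$, and $|G_R-P_R|\le C|x|^{m+1}/R$. So any limit of $P_R/\|P_R\|$ as $R\to\infty$ is a non-zero polynomial vanishing on $\supp\nu$.

Outside a large disc, the zero set of this polynomial consists of at most $2m$ disjoint analytic arcs tending to infinity, each with a Puiseux expansion. We keep those that meet $\supp\nu$ in an unbounded set and call them \emph{branches}. After removing bounded pieces, each branch is a graph over a half-line, with slope at most $2\ve$ in modulus. The slope is constant or strictly monotone. The rest of $\supp\nu$ is bounded and does not accumulate on the branches. There is at least one branch on the right and one on the left.

\smallskip
\emph{Step 2: two kinds of branches.} If the limit direction of a branch is not null, Lemma \ref{arc} shows that far out it has a smooth density with a positive limit. We say that it is of the first kind.

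If the limit direction is null, the branch is a horizontal half-line. Indeed, otherwise Lemma \ref{arc} would make its density unbounded. We say that such a branch is of the second kind.

Every branch lies in $Z(\nu)$. For the first kind this is clear. If $x$ lies on a branch of the second kind, the mass on the horizontal line through $x$ does not contribute to $\int\Omega(y-x)e^{-t|y-x|^2}d\nu(y)$, and the remaining mass is at a positive distance from $x$. So this integral is real analytic along the branch. It vanishes on $\supp\nu$, which has no isolated points, and hence on the whole branch. Since $t>0$ is arbitrary, uniqueness for the Laplace transform gives $x\in Z(\nu)$.

\smallskip
\emph{Step 3: for small $\eta$ there is only one branch on each side.} Suppose that, for a sequence $\eta\to0$, there are measures with at least two branches on the right. Take $R$ large. Some branch $\Gamma$ has mass at least $c_0R/(4m)$ over $[R,2R]$. Let $\Gamma'\neq\Gamma$ be the highest or the lowest branch on the right, and let $h(s)\lesssim\ve s$ be the vertical distance between $\Gamma$ and $\Gamma'$.

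Cover $[R,2R]$ by consecutive intervals $[s,s+\ve^{-1/2}h(s)]$. Over one of them, $J$, the branch $\Gamma$ has mass at least $c|J|$. Translate and rescale so that $J=[0,\ve^{-1/2}]$ and $0\in\Gamma'$. Over $3J$ each branch stays within $O(\ve^{1/2})$ of a horizontal line. Along a subsequence the heights $y_l\in[-\infty,\infty]$ of these lines converge, and so do the mean densities $g_l$ of the branches over $J$. The limit heights are all non-negative or all non-positive, and $\Gamma$ gives $|y_l|=1$ with $g_l>0$.

Average the identity $\Phi^\nu_\vp(x)=0$ over the points $x\in\Gamma'$ with $\re x\in J$, and use Fubini's theorem. The ends of $J$ contribute $O(1/|J|)$. In the limit,
$$0\in Z\Bigl(\sum_{|y_l|<\infty}g_l\,\HH\rest(\R+iy_l)\Bigr).$$
Lines through $0$ contribute nothing. Taking $\vp$ supported just beyond the distance to the nearest other line of positive weight, we contradict Lemma \ref{lines}(2). The left side is treated in the same way.

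\smallskip
\emph{Step 4: conclusion.} We distinguish three cases.

\emph{Case 1: both branches are of the second kind.} Up to sign, some coordinate of $\omega$ is $a\theta^n+O(\theta^{n+1})$ with $a>0$ and $n\geq1$. When $|v/u|$ is small, this coordinate of $\Omega(u+iv)$ has the sign of $u^{n+1}v^n$.

If $n$ is even, take $x$ far out on the right branch. All the mass off the horizontal line through $x$ contributes to $\Phi^\nu_\vp(x)$ with the same strict sign, so there is no such mass.

If $n$ is odd, take $x\in Z(\nu)$ whose height is not strictly between those of the branches. On large circles about $x$ no cancellation is possible, so both branches have the height of $x$. Taking $x$ on a branch shows that the two heights agree. Taking any $x\in\supp\nu$ then finishes this case.

\emph{Case 2: the branches are of different kinds.} Take $x$ on the branch of the second kind. On a large circle about $x$ only the other branch contributes, and it gives a single non-zero term in \eqref{circle}. This is impossible.

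\emph{Case 3: both branches are of the first kind.} Let $\theta_\pm$, close to $0$, be their limit directions, and let $g_\pm$ be their limit densities. Fix $u$ far out on the right branch, and let $x\to\infty$ along that branch. The circle about $x$ through $u$ meets $\supp\nu$ only at $u$ and at one point beyond $x$. In the limit, \eqref{circle} gives
$$g(u)=g_+\cos(\theta(u)-\theta_+).$$
By Lemma \ref{arc}, $\omega_1(\theta(u))\cos^2(\theta(u)-\theta_+)$ is then a non-zero constant. If $\theta(u)$ were not constant, analyticity would make $\omega_1(\theta)\cos^2(\theta-\theta_+)$ equal to this constant for all $\theta$, which is absurd. So both branches are half-lines with constant densities.

Suppose that some point $x$ of the right branch is not on the line containing the left branch. Applying \eqref{circle} to large circles about $x$ gives
$$g_-\,\omega(\theta_-+\phi)=g_+\,\omega(\theta_+)\cos\phi$$
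for $\phi$ in an interval. Then $\theta_-$ is an axis, which is excluded. So the branches lie on one line $L$, and $g_+=g_-$ by \eqref{circle}. Thus $\nu$ agrees with a flat measure on $L$ outside a compact set. By Lemma \ref{lines}(2), $\supp\nu\subset Z(\nu)\subset L$.
\end{proof}

If $\R$ is axial the proposition fails, since any finite sum of horizontal flat measures has $Z(\nu)=\C$. To find a substitute we need two lemmas.

\begin{lemma}\label{contin}
Let $\nu$ be symmetric, and suppose that each function $\Phi^\nu_\vp|_{\R}$ vanishes to infinite order at $0$. Then $\Phi^\nu_\vp(s)=0$ whenever $s\in\R$ and $\supp\vp\subset(|s|,\infty)$.
\end{lemma}

\begin{proof}
For $y\ne0$ and $-1<\xi<1$, let $s=s(y,\xi)$ be the real solution of $s=\xi|y-s|$. Put $\varrho=|y-s|$ and $J=\varrho^{-1}\partial_\xi s>0$. These functions are real analytic, and homogeneous in $y$. For $\psi(r)=r^{i\lambda}e^{-(\log r)^2}$, $\lambda\in\R$, set
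$$U(\xi)=\int\Omega(y-s)\,\psi(\varrho)\,J\,d\nu(y).$$
Near each point of $(-1,1)$ the integrand extends holomorphically in $\xi$, uniformly in $y$, with the bound $Ce^{-(\log|y|)^2/2}$. So $U$ is real analytic. By Lagrange's inversion formula,
$$U^{(q)}(0)=\frac{d^q}{ds^q}\Big|_{s=0}\int\Omega(y-s)\,\psi(|y-s|)\,|y-s|^q\,d\nu(y).$$
This is zero, because the hypothesis extends to $\vp=r^q\psi$ by approximation. Hence $U\equiv0$.

By uniqueness for the Fourier transform in $\log r$, we also have $U\equiv0$ for every $\psi\in C_c(0,\infty)$. Given $f\in C_c(\{(s,r):|s|<r\})$, use $\psi(r)=rf(\xi r,r)$ for each $\xi$, integrate in $\xi$, and change the variable from $\xi$ to $s$. The result is
$$\iint\Omega(y-s)\,f(s,|y-s|)\,ds\,d\nu(y)=0,$$
and the lemma follows.
\end{proof}

\begin{lemma}\label{junction}
Suppose that no axis is null. Let $\nu$ be symmetric and carried, near a point $p$, by finitely many axial lines through $p$. Then near $p$ it has constant density on each of these lines.
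\end{lemma}

\begin{proof}
By Lemma \ref{arc} the density is constant near $p$ on each ray from $p$. Blowing up at $p$, we obtain a symmetric measure with constant densities $g_j^\pm$ on the rays $\pm\R_+e_j$, where $e_j=e^{i\theta_j}$. We may assume that $g_j^+>0$ for all $j$.

Apply \eqref{circle} with centre $e_l$ and radii tending to $1$ from above and from below. No two of the lines are perpendicular, so the intersections away from the origin contribute equally to both limits. Subtracting, and using $\Omega(e_l)\ne0$, we get
$$\sum_j\frac{g_j^+-g_j^-}{\cos(\theta_j-\theta_l)}=0\quad\text{for every }l.$$
Now $1/\cos(\theta_j-\theta_l)=2e_je_l/(e_j^2+e_l^2)$, and the numbers $e_j^2$ are distinct. By Cauchy's determinant formula this matrix is invertible. So $g_j^+=g_j^-$.
\end{proof}

\begin{propo}\label{liouaxis}
Suppose that $\R$ is axial and that no axis is null. Let $\nu$ be symmetric, with $\nu(B(x,r))\ge r/C_0$ for $x\in\supp\nu$ and $r>0$. Suppose that at $\nu$-a.e.\ point the tangent line of $\nu$ is axial and its density $g$ is at least $c_0$. If \eqref{near} holds with $\eta$ small enough, depending on $K$, $C_0$ and $c_0$, then $\nu$ is a flat measure on a horizontal line.
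\end{propo}

\begin{proof}
Tangent lines and densities exist by Proposition \ref{rect}. By the lower bound for $\nu$, the set $\supp\nu\setminus B(0,1)$ lies in a double cone about $\R$, as narrow as we wish. Moreover, the left and right halves of $B(0,R)$ have mass at most $\frac32c_0R$ for $R\ge1$. We record a consequence:

\begin{itemize}
\item[$(*)$] A half-line on which $\nu$ has positive constant density is horizontal. At most one line contains such a half-line pointing right, and at most one contains such a half-line pointing left.
\end{itemize}

Suppose first that $Z_\infty(\nu)$ is not contained in a line. Then \eqref{diff} holds for a fixed non-zero component of $\Omega$. A periodic signed measure supported within a bounded distance of the cone is zero if its period is not in the closed cone. So we can cancel from \eqref{diff}, one at a time, the factors with $e_j$ not horizontal. Thus $\nu$ is invariant under horizontal translations. By Proposition \ref{rect} it is a sum of flat measures, and $(*)$ applies.

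Now suppose that $Z_\infty(\nu)$ lies in a line $L$. Recall that $\supp\nu\setminus L$ is covered by countably many $C^\infty$ curves. Almost every $x$ in this set lies on one such curve, and is a limit of other points of $\supp\nu$ on it at which the curve has the same axial tangent direction as at $x$. For such $x$, the curve has contact of infinite order with its tangent line $L_x$, and each $\Phi^\nu_\vp$ vanishes to infinite order along the curve at $x$. By Lemma \ref{contin},
$$\Phi^\nu_\vp=0\ \text{ on }L_x\cap B(x,r)\quad\text{whenever }\supp\vp\subset(r,\infty).$$

Let $p\notin L$. Only finitely many lines $L_x$ occur for $x$ near $p$. Otherwise there would be distinct parallel lines $L_{x_n}$ with $x_n\to p$, and every $\Phi^\nu_\vp$ would vanish to infinite order at $p$. So Lemma \ref{junction} applies at every $p\notin L$, and the part of $\nu$ off $L$ is a sum of half-lines with constant densities. By $(*)$, $\nu$ is carried by at most three lines, and those which carry mass are axial. Now Lemma \ref{junction} applies at every point. Hence $\nu$ is a sum of flat measures, and $(*)$ finishes the proof.
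\end{proof}

\section{Reductions}

Both theorems will follow from the next statement.

\begin{propo}\label{main}
Let $E$ be a Borel set of finite length and $\mu=\HH\rest E$. Let $F\subset E$ be a purely unrectifiable Borel set on which $T\mu$ exists. Then $\mu(F)=0$ in each of the following situations:
\begin{itemize}
\item[(I)] $K$ has no axis;
\item[(II)] $K$ has no null axis, and $\mu$ has positive lower density on $F$.
\end{itemize}
\end{propo}

The proof occupies the rest of this section and the next two. Assume that $\mu(F)>0$. The upper density of $\mu$ is positive and finite $\mu$-a.e. Let $\Tan(x)$ be the set of weak limits of $\mu_{x,r}$ as $r\to0$. By the theorems of Egorov and Lusin, we may choose $C_0$ and shrink $F$ to a compact set of positive measure with the following properties.
\begin{itemize}
\item For $x\in F$ and $r>0$ we have $\mu(B(x,r))\le C_0r/2$. In situation (II) also $\mu(B(x,r))\ge r/C_0$ for $r\le1$.
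\item The convergence $T_\ve\mu\to T\mu$ is uniform on $F$.
\item The compact set $\Tan(x)\subset\MM$ depends continuously on $x\in F$ in the Hausdorff metric, and $\delta(\mu_{x,r},\Tan(x))\to0$ uniformly on $F$.
\end{itemize}
The map $x\mapsto\Tan(x)$ is Borel, being the limit of the closures of $\{\mu_{x,r}:r\le1/n\}$, so these theorems apply.

Fix $x_0\in F$ at which the upper density is positive and $\mu(B(x_0,r)\setminus F)=o(r)$. Put $\TT=\Tan(x_0)$.

\begin{lemma}\label{tangents}
Let $x_j\in F$, $x_j\to x_0$, $r_j\to0$ and $\mu_{x_j,r_j}\to\nu$. Then $\nu\in\TT$. If $y_j\in F$ and $(y_j-x_j)/r_j\to y$, then $y\in Z(\nu)$, and in situation {\rm(II)} also $y\in\supp\nu$.

Every $\nu\in\TT$ is symmetric, and $\nu_{y,r}\in\TT$ for $y\in\supp\nu$ and $r>0$. In situation {\rm(II)}, $\nu(B(y,r))\ge r/C_0$ for such $y$ and $r$.
\end{lemma}

\begin{proof}
The third property of $F$ gives $\nu\in\TT$. With $\psi(t)=t\vp(t)$ we have
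$$\Phi_\vp^{\mu_{x,r}}(0)=\int_0^\infty\psi'(t)\,T_{tr}\mu(x)\,dt.$$
Since $\int\psi'=0$, this tends to $0$ uniformly on $F$ as $r\to0$. Hence $y\in Z(\nu)$.

If $\nu=\lim\mu_{x_0,r_j}$ and $y\in\supp\nu$, the choice of $x_0$ provides $y_j\in F$ with $(y_j-x_0)/r_j\to y$. Then $\mu_{y_j,rr_j}\to\nu_{y,r}$. The remaining assertions follow from this and the first property of $F$.
\end{proof}

Let
$$V=\bigl\{(c,\theta):\ c>0,\ c\,\HH\rest e^{i\theta}\R\in\TT\bigr\}.$$
Proposition \ref{rect} applies to every $\nu\in\TT$. Blowing up $\nu$ shows that its density and tangent direction form a pair in $V$ at $\nu$-a.e.\ point. Since $\TT$ contains a non-zero measure, $V$ is not empty.

\begin{lemma}\label{extremal}
After a rotation, there is $(c_0,0)\in V$ for which one of the following holds.
\begin{itemize}
\item[(a)] The direction $0$ is not an axis. There are a coordinate $\omega_1$ of $\omega$ with $\omega_1(0)\ne0$, and a smooth function $w>0$ near $0$ with $(w/\omega_1)'(0)\ne0$, such that $c\,w(\theta)\le c_0w(0)$ for all $(c,\theta)\in V$ with $\theta$ near $0$.
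\item[(b)] The direction $0$ is not an axis. Every $(c,\theta)\in V$ with $\theta$ near $0$ has $\theta=0$ and $c\le c_0$.
\item[(c)] We are in situation {\rm(II)}. For every $(c,\theta)\in V$, $\theta$ is an axis and $c\ge c_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that some direction in $V$ is neither null nor an axis, and choose a coordinate $\omega_1$ that does not vanish there. Let $(\theta_1,\theta_2)$ be the maximal interval around this direction that contains no axis and no zero of $\omega_1$.

Then $\omega_1$ vanishes at an endpoint. If it did not, both endpoints would be axes, and repeated reflection would show that $\omega_1$ has constant sign, although $\omega_1(\theta+\pi)=-\omega_1(\theta)$. Say $\omega_1(\theta_1)=0$; the other case is analogous. The function $w(\theta)=(\theta_2-\theta)|\omega_1(\theta)|$ vanishes at both endpoints. As $\TT$ is compact, $c\,w(\theta)$ attains a positive maximum on the part of $V$ with $\theta_1<\theta<\theta_2$. Rotating the maximizing direction to $0$ gives (a).

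Otherwise $V$ has finitely many directions. If one of them is not an axis, the largest $c$ in that direction gives (b). If all are axes, we are in situation (II), so $c$ is bounded below on $V$. The smallest $c$ gives (c).
\end{proof}

Put $\nu_0=c_0\HH\rest\R$. For small $\eta>0$, let $\FF$ be the compact set of measures $\nu\in\TT$ that satisfy \eqref{near}. By Propositions \ref{liou} and \ref{liouaxis}, each $\nu\in\FF$ is carried by a line close to $\R$. Thus $\nu$ is the image of a measure $g(s)\,ds$ under $s\mapsto s+ia(s)$, where $a$ is affine and $|a|\le1/10$ on $[-1,1]$. We have $0\in Z(\nu)$, and $0\in\supp\nu$ in case (c). So Lemmas \ref{lines} and \ref{extremal} give the following description.

\begin{itemize}
\item In case (a), $g$ is constant, $a(0)=0$, and
\begin{equation}\label{onesided}
|g-c_0|+|a'|\approx\delta(\nu,\nu_0)\le\eta,\qquad g-c_0+c_0\frac{w'(0)}{w(0)}\,a'\le C\eta^2.
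\end{equation}
\item In case (b), $a$ is constant and $g\le c_0$. If $g\equiv c_0$, then $\nu=\nu_0$.
\item In case (c), $a=0$ and $g$ is a constant with $g\ge c_0$.
\end{itemize}
From now on the constants $c$ and $C$ do not depend on $\eta$.

\section{Construction of a Lipschitz graph}

Choose $r_j\to0$ with $\mu_{x_0,r_j}\to\nu_0$. To lighten the notation we write $\mu$ for $\mu_{x_0,r_j}$, and $F$ for the part of $(F-x_0)/r_j$ in the closed ball $B(0,10)$. All objects below depend on $j$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $j\to\infty$ with $\eta$ fixed, uniformly in the points, radii and intervals involved. Thus $\mu(B(0,10)\setminus F)=o(1)$, and by Lemma \ref{tangents} the set $F$ tends to $[-10,10]$ in the Hausdorff metric.

For $x\in F$ define the stopping radius
$$d(x)=\sup\bigl(\{0\}\cup\{r\in(0,1]:\ \delta(\mu_{x,r},\nu_0)>\eta\}\bigr).$$
This function is lower semicontinuous, and $d(x)=o(1)$. If $d(x)>0$, then $\delta(\mu_{x,d(x)},\nu_0)=\eta$.

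Consider a limit of measures $\mu_{x,r}$ with $x\in F$, $r>0$ and $d(x)\le r\le100$. If $r\to0$, the limit satisfies \eqref{near}. If $r$ stays away from $0$, the limit is $\nu_0$. So Lemma \ref{tangents} gives
\begin{equation}\label{approx}
\delta(\mu_{x,r},\FF)=o(1)\quad\text{for }x\in F,\ r>0,\ d(x)\le r\le100.
\end{equation}

If in addition $y\in F$ and $r=|y-x|$, then any limit of $(y-x)/r$ lies in $Z(\nu)$ for some $\nu\in\FF$, and in $\supp\nu=\R$ in case (c). In cases (a) and (b) we have $Z(\nu_0)=\R$, so for small $\eta$ the limit has imaginary part less than $1/2$ in modulus. Hence, for large $j$,
\begin{equation}\label{cone}
|x-y|\le\max\bigl(d(x),\,2|\re(x-y)|\bigr)\quad\text{for }x,y\in F.
\end{equation}
In particular $\{d=0\}$ lies on a Lipschitz graph. Since $F$ is purely unrectifiable, $\{d=0\}$ has zero length.

Define the $1$-Lipschitz function
$$D(s)=\min_{x\in F}\bigl(|s-\re x|+d(x)\bigr),\qquad s\in\R,$$
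and let $x(s)$ be a minimizer. Then $D=o(1)$ on $[-5,5]$. By \eqref{cone}, the part of $F$ above $\{D=0\}$ is $\{d=0\}$, and
\begin{equation}\label{xs}
|x(s)-x(t)|\lesssim|s-t|+D(s)+D(t).
\end{equation}
The set $\{D=0\}$ is the projection of $\{d=0\}$, so it has measure zero.

Let $\mathcal W$ be the family of maximal half-open dyadic intervals $I\subset[-4,4)$ with $10|I|\le\inf_ID$. They partition $[-4,4)\setminus\{D=0\}$, and $10|I|\le D\le22|I|$ on $I$. For $I\in\mathcal W$ with centre $s_I$, put
$$x_I=x(s_I),\qquad r_I=100|I|,\qquad Q_I=\{z\in B(x_I,r_I):\ \re z\in I\}.$$
By \eqref{cone}, $Q_I$ contains every point of $F$ above $I$.

By \eqref{approx}, $\mu_{x_I,r_I}$ is within $o(1)$ of some $\nu_I\in\FF$. Undoing the rescaling, we obtain an affine function $a_I$ and a density $g_I$, with $\mu(Q_I)=\int_Ig_I+o(1)|I|$. Define $\rho$ on $I$ by adding to $g_I$ the constant, of size $o(1)$, that makes $\int_I\rho=\mu(Q_I)$. For every Lipschitz function $f$ we then have
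\begin{equation}\label{transport}
\Bigl|\int_{Q_I}f\,d\mu-\int_If(s+ia_I(s))\,\rho(s)\,ds\Bigr|\le o(1)\,|I|^2\operatorname{Lip}(f|_{Q_I}).
\end{equation}
Sum this over $I$, with $f$ depending only on $\re z$. Since $\mu\to\nu_0$ and $\mu(B(0,10)\setminus F)=o(1)$, we get
\begin{equation}\label{weak}
\rho\to c_0\quad\text{weak* in }L^\infty[-4,4].
\end{equation}

In case (a) we also join the lines to form a graph. If $I,I'\in\mathcal W$ are adjacent, their lengths are comparable and the two flat measures approximate $\mu$ in a common ball. So $|a_I-a_{I'}|=o(1)|I|$ at the common endpoint. Let $A$ equal $a_I$ at the left endpoint of each $I$, and at $4$ for the last interval, and interpolate linearly. On $I$ we have
$$|A-a_I|=o(1)|I|,\qquad A'=a_I'+o(1),\qquad |s+iA(s)-x(s)|\lesssim D(s).$$
If $D$ has a zero between $s$ and $t$, then $D(s),D(t)\le|s-t|$, and \eqref{xs} gives $|A(s)-A(t)|\lesssim|s-t|$. So $A$ extends to a Lipschitz function on $[-4,4]$. We extend it to $\R$ by constants. As $\{D=0\}$ has measure zero, \eqref{onesided} gives, for large $j$,
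\begin{equation}\label{sizes}
\|A'\|_\infty+\|\rho-c_0\|_\infty\le C\eta,\qquad \|A\|_\infty=o(1).
\end{equation}
Also \eqref{transport} holds with $A$ in place of $a_I$. In cases (b) and (c) no graph is needed, and we read $A'$ as $0$ in the next lemma.

\begin{lemma}\label{lower}
We have
$$\liminf_{j\to\infty}\int_{-1}^1\bigl(|\rho-c_0|+|A'|\bigr)\,ds>0.$$
In case (a) this limit is at least $c\,\eta$.
\end{lemma}

\begin{proof}
By compactness and the description of $\FF$, there are $\Lambda\ge1$ and $\gamma>0$ such that every $\nu\in\FF$ with $\delta(\nu,\nu_0)=\eta$ satisfies
\begin{equation}\label{defect}
\Bigl|\frac1{2\Lambda}\int_{-\Lambda}^\Lambda(g-c_0)\,ds\Bigr|+|a'|\ge\gamma.
\end{equation}
In case (a) we take $\Lambda=1$ and $\gamma=c\eta$.

For $x\in F$ with $|\re x|\le1/2$ and $d(x)>0$, let $J_x\subset[-1,1]$ be the interval with centre $\re x$ and radius $\Lambda d(x)$. Select disjoint intervals $J_x$ whose fivefold dilates cover all the centres. By \eqref{cone}, the part of $F$ above $5J_x$ has measure at most $C|J_x|$. So the selected intervals have total length at least $c$. Since $\mu(B(0,10)\setminus F)=o(1)$, we may discard intervals of total length $o(1)$ so that, above each remaining $J_x$, the set $B(0,10)\setminus F$ has measure $o(1)|J_x|$.

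Fix a remaining interval. By \eqref{approx} and compactness, $\mu_{x,d(x)}$ is within $o(1)$ of some $\nu\in\FF$ with $\delta(\nu,\nu_0)=\eta$. Every $I\in\mathcal W$ that meets $J_x$ has $|I|\le|J_x|$, and $Q_I\subset B:=B(x,C|J_x|)$ by \eqref{cone}. Above $J_x$, these sets $Q_I$ cover $B$ up to $\mu$-measure $o(1)|J_x|$. So by \eqref{transport} the mean of $\rho$ on $J_x$ differs by $o(1)$ from the mean of $g$ on $[-\Lambda,\Lambda]$.

In case (a), apply \eqref{transport} also to the distance $f$ from the line carrying $\nu$, scaled back. Since $\int_Bf\,d\mu=o(1)|J_x|^2$ and $\rho\ge c$, the Lipschitz graph of $A$ stays within $o(1)|J_x|$ of that line above $J_x$. So the mean of $A'$ on $J_x$ is $a'+o(1)$.

By \eqref{defect}, $\int_{J_x}(|\rho-c_0|+|A'|)\ge(\gamma-o(1))|J_x|$. Summing over the intervals proves the lemma.
\end{proof}

In case (b) we have $\rho\le c_0+o(1)$, and in case (c) we have $\rho\ge c_0-o(1)$. Together with \eqref{weak}, either bound gives $\rho\to c_0$ in $L^1$. This contradicts Lemma \ref{lower}. So only case (a) remains.

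\section{The main step}

We are now in case (a). Let $k$ be the coordinate of $K$ corresponding to $\omega_1$. Put $\Gamma(s)=s+iA(s)$, and let $\sigma$ be the image under $\Gamma$ of $\rho\,ds$ on $[-3,3]$.

We use two classical facts. The first is the theorem of Coifman, McIntosh and Meyer \cite{CMM}: the operators
$$\mathcal C_nu(s)={\rm p.v.}\int_{-3}^3\frac{(A(t)-A(s))^n}{(t-s)^{n+1}}\,u(t)\,dt$$
and their truncations have norm at most $C^{n+1}\|A'\|_\infty^n$ on $L^2$. The second is the weak type estimate on Lipschitz graphs: for every finite measure $\tau$ and every $\lambda>0$,
\begin{equation}\label{weaktype}
\Bigl|\Bigl\{s:\ \sup_{\ve>0}|T_\ve\tau(\Gamma(s))|>\lambda\Bigr\}\Bigr|\le\frac{C\|\tau\|}{\lambda},
\end{equation}
see \cite[Chapter 20]{M2} or \cite[Chapter 2]{T3}.

Fix a smooth non-decreasing function $\chi$, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Put $k_r(z)=k(z)\chi(|z|/r)$, so that $|\nabla k_r(z)|\lesssim(r+|z|)^{-2}$. For $0<r<1$ and a measure $\tau$ define
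$$S_r\tau(z)=\int(k_r-k_1)(y-z)\,d\tau(y),$$
and let $S_0\tau$ be the limit as $r\to0$. These depend only on the restriction of $\tau$ to $B(z,1)$. Since $\sigma$ is flat near $\Gamma(s)$ for a.e.\ $s\in[-3,3]$, the limit $S_0\sigma(\Gamma(s))$ exists for such $s$.

\begin{lemma}\label{small}
As $j\to\infty$, $S_0\sigma\circ\Gamma\to0$ in measure on $[-1,1]$.
\end{lemma}

\begin{proof}
Fix $\ve\in(0,1)$. It is enough to consider the points $s\in[-1,1]$ that lie in some $I\in\mathcal W$, at distance more than $r:=\ve|I|$ from its endpoints. Put $z=\Gamma(s)$. As $\sigma$ is flat in $B(z,r)$, we have $S_0\sigma(z)=S_r\sigma(z)$. In $B(z,1)$,
$$\sigma=\mu-\tau-\sum_{J\in\mathcal W}\bigl(\mu\rest Q_J-\sigma_J\bigr).$$
Here $\sigma_J$ is the image of $\rho\,ds\rest J$ under $\Gamma$, and $\tau$ is the restriction of $\mu$ to $B(0,3)\setminus\bigcup_JQ_J$. We estimate the three terms in turn.

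The uniform convergence of the principal values on $F$ gives $S_r\mu(x_I)=o(1)$. Replacing $x_I$ by $z$ changes the integral of $k_1$ by $O(|z-x_I|)=o(1)$. It changes the integral of $k_r$ by
$$\int\bigl(k_{\ve/100}(y-z')-k_{\ve/100}(y)\bigr)\,d\mu_{x_I,r_I}(y),\qquad z'=\frac{z-x_I}{r_I}.$$
The integrands are equicontinuous and bounded by $C_\ve(1+|y|)^{-2}$. The point $z'$ is within $o(1)$ of the line through $0$ that carries the flat measure $\nu_I$. If $z'$ is on that line, the corresponding integral against $\nu_I$ vanishes. Hence $S_r\mu(z)=o(1)$.

Since $\|\tau\|=o(1)$, the term $S_r\tau(z)$ tends to $0$ in measure, by \eqref{weaktype}.

By \eqref{transport}, the last term contributes at most
$$o(1)\,C_\ve\sum_{J\in\mathcal W}\frac{|J|^2}{(|I|+\dist(s,J))^2}.$$
As $D$ is $1$-Lipschitz, $|I|+\dist(s,J)\gtrsim|J|+\dist(s,J)$. So the integral of this bound in $s$ is at most $o(1)\,C_\ve\sum_J|J|$, which tends to $0$.
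\end{proof}

\begin{lemma}\label{linear}
The function $u=\omega_1(0)(\rho-c_0)+c_0\,\omega_1'(0)A'$ satisfies
$$\|u\|_{L^2[-1,1]}\le C\eta^2+o(1).$$
\end{lemma}

\begin{proof}
For small $b$ write $k(1+ib)=\sum_{n\ge0}f_nb^n$. Then $f_0=\omega_1(0)$, $f_1=\omega_1'(0)$ and $|f_n|\le C^{n+1}$. By oddness and homogeneity,
$$k(\Gamma(t)-\Gamma(s))=\sum_{n\geq0}f_n\,\frac{(A(t)-A(s))^n}{(t-s)^{n+1}}.$$
Write $H=\mathcal C_0$. By \eqref{weak} and \eqref{sizes}, $\int k_1(y-\Gamma(s))\,d\sigma(y)$ tends to $c_0f_0\,H1(s)$ uniformly on $[-1,1]$. Hence, on this interval,
$$S_0\sigma\circ\Gamma=f_0\,H(\rho-c_0)+\sum_{n\ge1}f_n\,\mathcal C_n\rho+o(1).$$
Integration by parts gives $\mathcal C_11=HA'+o(1)$ on $[-1,1]$. By \eqref{sizes}, $\mathcal C_1(\rho-c_0)$ and the sum of the terms with $n\ge2$ have $L^2$ norm at most $C\eta^2$. Therefore
$$\|Hu-S_0\sigma\circ\Gamma\|_{L^2[-1,1]}\le C\eta^2+o(1).$$
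The functions $Hu$ are bounded in $L^4$. So Lemma \ref{small} gives $\|Hu\|_{L^2[-1,1]}\le C\eta^2+o(1)$.

Let $u_1=u\mathbf 1_{[-1,1]}$. The functions $u$ are bounded and tend to $0$ weak*. By dominated convergence, $H(u-u_1)\to0$ in $L^2[-1,1]$ and $Hu_1\to0$ in $L^2(\R\setminus[-1,1])$. Thus
$$\pi\|u_1\|_2=\|Hu_1\|_{L^2(\R)}\le C\eta^2+o(1).\qedhere$$
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{main}]
Put
$$v=\rho-c_0+c_0\frac{w'(0)}{w(0)}\,A'.$$
By \eqref{onesided}, $v\le C\eta^2+o(1)$. By \eqref{weak} and \eqref{sizes}, $\int_{-1}^1v=o(1)$. Hence $\|v\|_{L^1[-1,1]}\le C\eta^2+o(1)$.

Since $(w/\omega_1)'(0)\ne0$, the functions $u$ and $v$ are independent linear combinations of $\rho-c_0$ and $A'$. With Lemma \ref{linear} we obtain
$$\int_{-1}^1\bigl(|\rho-c_0|+|A'|\bigr)\,ds\le C\eta^2+o(1).$$
Lemma \ref{lower} now gives $c\eta\le C\eta^2$, which is false for small $\eta$.
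\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}

Apply Proposition \ref{main} to the purely unrectifiable part of $E$, with a null set removed. This gives the implication (1)$\Rightarrow$(2) of Theorem \ref{thmB}. Together with the existence of principal values on rectifiable sets, it also gives Theorem \ref{thmA}. The implication (2)$\Rightarrow$(3) is trivial, and (3)$\Rightarrow$(1) is Theorem \ref{huo}. For completeness we prove the latter by a version of Huovinen's construction, which covers vector valued kernels.

\begin{proof}[Proof of Theorem \ref{huo}]
Let $0$ be a null axis. Then
\begin{equation}\label{nullaxis}
K(-u+iv)=-K(u+iv),\qquad|K(u+iv)|\le C|v|/u^2.
\end{equation}
Put $\ell_1=1/2$, $h_n=16^{-n}\ell_n$ and $\ell_{n+1}=16^{-n}h_n$. Start from $[0,1]$. At stage $n\geq1$, cut each segment into pieces of length $2\ell_n$, and translate the right half of each piece by $-\ell_n+ih_n$. After stage $n$, no point moves by more than $2\ell_{n+1}$ in total. Let $\mu$ be the limit of the length measures, and let $E=\supp\mu$.

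A ball of radius at most $3\ell_n$ meets at most two of the lines that carry the segments of stage $n$. Using stage $n$ for the radii between $\ell_{n+1}$ and $\ell_n$, we see that $\mu$ is AD-regular. The parts of $E$ that descend from the segments of one stage are disjoint translates of each other. So $\HH\rest E$ is a constant multiple of $\mu$. The projections of $E$ on the coordinate axes have lengths at most $2^{-n}$ and $2^{n+1}h_{n+1}$ for every $n$. Both are null, so $E$ is purely unrectifiable.

Fix $x\in E$. Let $\mu^n$ be the part of $\mu$ that lay on the same horizontal line as $x$ before stage $n$, but not after it. Then $\mu=\sum_n\mu^n$, and each $\mu^n$ is supported away from $x$. Let $\sigma^n$ be the position of $\mu^n$ just after stage $n$. It is length measure on a subset of a horizontal line at distance about $h_n$ from $x$. This subset contains a vertical translate of the segment of stage $n$ from which $x$ descends.

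By the Borel--Cantelli lemma, for $\mu$-a.e.\ $x$ and all large $n$, the number $\re x$ is at distance at least $4^{-n}\ell_n$ from the ends of the projection of that segment. By \eqref{nullaxis}, the part of $\sigma^n$ within this horizontal distance of $x$ contributes nothing to $T_\ve\sigma^n(x)$. The rest contributes at most $Ch_n/(4^{-n}\ell_n)=C4^{-n}$.

Passing from $\sigma^n$ to $\mu^n$ moves each point by at most $2\ell_{n+1}$. The resulting change in the kernel costs at most $C\ell_{n+1}/h_n$. Mass can cross the circle $\partial B(x,\ve)$ only if $\ve\gtrsim h_n$, and that mass is at most $C(\ve\ell_{n+1})^{1/2}$. So it costs at most $C(\ell_{n+1}/h_n)^{1/2}=C4^{-n}$.

Hence $\sup_\ve|T_\ve\mu^n(x)|\le C4^{-n}$ for all large $n$, and $T\mu(x)$ exists by dominated convergence.
\end{proof}

\end{document}
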